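# The pinwheel tiling has singular diffraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the diffraction measure of the Conway–Radin pinwheel tiling has no absolutely continuous part. Apart from the central peak it is singular continuous, and it is carried by circles whose radii form a set of Hausdorff dimension zero. The same holds for the entire spectrum of the pinwheel dynamical system. The proof rests on a coincidence property of the pinwheel subdivision.

## 1 Introduction

The long-range order of a solid is usually read from its diffraction pattern. In the mathematical model [3], this pattern is a measure with three possible components. A pure point part represents Bragg peaks, an absolutely continuous part represents diffuse scattering, and a singular continuous part lies between the two. A basic question about any aperiodic structure is which of these occur.

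The pinwheel tiling [11] is the standard example of a perfectly ordered structure whose tiles appear in infinitely many orientations. Its diffraction is circularly symmetric [10, 12], so the only Bragg peak is at the origin. Numerical studies by Baake, Frettlöh and Grimm [1] and by Grimm and Deng [8] show rings, like those of a powdered square lattice, and leave open the possibility of a diffuse background. To our knowledge, it has remained unknown whether there is an absolutely continuous part. The usual criteria for excluding one [2, 4] assume finitely many tiles up to translation and do not apply.

In this paper we show that there is no absolutely continuous part. In fact, the diffraction and all spectral measures of the tiling are carried by a zero-dimensional family of circles. This determines the spectral type. We do not decide whether an individual circle can have positive mass.

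Our method has a parallel in the study of path lengths in the tiling. Ganguly, Vavasis and Papoulia [7], extending Radin and Sadun [13], subdivide a fixed triangle repeatedly and prove that edge paths become asymptotically straight. They first follow the rotations of the subtriangles to find one that is placed as required. They then show that this gain, being available at every scale, leaves no defect in the limit. We also subdivide fixed triangles, and take two similar steps for a different defect, namely the set on which the subdivisions of two overlapping triangles disagree. Where they use a compactness argument, we use a recurrence argument for the angle between the two triangles.

Section 2 fixes notation. In Section 3 we show that two overlapping tiles with commensurate positions have a common subtile. In Section 4 we show that common subtiles fill almost all of the overlap. This is an analogue, for infinitely many orientations, of the coincidence conditions of Dekking [5] and Solomyak [14]. Section 5 converts it into information about frequencies, and Section 6 contains the main theorem.

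## 2 Pinwheel tilings

We identify the plane with $\mathbb C$ and write $x\cdot\xi=\operatorname{Re}(x\bar\xi)$, $e(t)=e^{2\pi it}$ and $\lambda=2+i$. The area of a set $O$ is $|O|$. The letter $C$ stands for absolute constants.

A *tile* is a triangle with vertices $x$, $x+2u$, $x+i\chi u$, where $u\ne0$ and $\chi=\pm1$. We call $u$ its *frame*, $\chi$ its *sign*, and $c=x+u(1+i\chi)/2$ its *control point*. We denote the tile by $(c,u,\chi)$. It has *level* $n$ if $|u|=5^{n/2}$.

The pinwheel subdivision cuts a tile into five *children*. The $j$th children of $(c,u,+)$ and of $(c,u,-)$ are, respectively,

$$
(c+\delta_ju/\lambda,\ \epsilon_ju/\lambda,\ \chi_j)
\qquad\text{and}\qquad
(c+\bar\delta_ju/\bar\lambda,\ \bar\epsilon_ju/\bar\lambda,\ -\chi_j).
\tag{1}
$$

The constants are given below. The last column lists the children of the positive tile with vertices $0,\ 4+2i,\ -1+2i$.

| $j$ | $\delta_j$ | $\epsilon_j$ | $\chi_j$ | vertices |
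|---|---|---|---|---|
| 1 | $-1$ | $-i$ | $-$ | $2i,\ 0,\ -1+2i$ |
| 2 | $-i$ | $1$ | $-$ | $i,\ 2+i,\ 0$ |
| 3 | $0$ | $1$ | $+$ | $i,\ 2+i,\ 2i$ |
| 4 | $1$ | $-1$ | $+$ | $2+2i,\ 2i,\ 2+i$ |
| 5 | $2$ | $1$ | $-$ | $2+2i,\ 4+2i,\ 2+i$ |

We write $T[j]$ for the $j$th child of $T$, $T[jk]$ for the $k$th child of $T[j]$, and so on. These tiles and $T$ itself are the *descendants* of $T$. The descendant of depth $t$ containing a point $y$ is $T_t(y)$. Two children keep the sign of their parent and three reverse it. Hence, for almost every $y$, both signs occur infinitely often among the $T_t(y)$.

Let $X$ be the space of pinwheel tilings of the plane by tiles of level 0. We use two known facts [11, 12]; see also [10].

- For each $n\ge0$, every $\omega\in X$ is the subdivision of a unique pinwheel tiling by tiles of level $n$, called its *supertiles*.
- The space $X$ has exactly one translation-invariant probability measure $\mu$. It is therefore ergodic and invariant under rotations.

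Let $S_n(\omega)$ be the supertile of level $n$ containing the origin. By translation invariance, given the frame and sign of $S_n$, the origin is uniformly distributed in it. It follows that the $S_n$ almost surely exhaust the plane. Thus the functions that depend on only one $S_n$ are dense in $L^2(\mu)$.

The *spectral measure* $\sigma_g$ of $g\in L^2(\mu)$ is defined by

$$
\int g(\omega-z)\overline{g(\omega)}\,d\mu(\omega)=\int e(z\cdot\xi)\,d\sigma_g(\xi).
$$

The *diffraction measure* $\hat\gamma$ is the Fourier transform of the autocorrelation of the control points, and it is the same for all $\omega$ [10]. Dworkin's identity [6] relates the two. If $\phi$ is continuous with compact support and $g(\omega)=\sum_c\phi(-c)$, summed over the control points of $\omega$, then

$$
\sigma_g=|\hat\phi|^2\,\hat\gamma. \tag{2}
$$

## 3 Common descendants

In this section we find one subtile shared by two overlapping tiles. We use the fact, noted in [1], that pinwheel tiles lie on rotated square lattices.

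Let $A=\mathbb Z[i][1/5]$. A tile is *standard of type* $(a,b)$ if its frame is $\lambda^a\bar\lambda^b$ times a power of $i$ and its vertices lie in $\lambda^a\bar\lambda^b\mathbb Z[i]$. Its children are standard. They have type $(a-1,b)$ if the tile is positive and type $(a,b-1)$ if it is negative.

The centers of the squares of this lattice form the set

$$
\mathcal C_{a,b}=\lambda^a\bar\lambda^b\Big(\tfrac{1+i}{2}+\mathbb Z[i]\Big).
$$

The union of these sets is $\mathcal C=\frac{1+i}2+A$. For $y\in\mathcal C$, the number $(1-i)y$ lies in $A$ and is prime to $1+i$. Let $\alpha(y)$ and $\beta(y)$ be the exponents of the Gaussian primes $\lambda$ and $\bar\lambda$ in it. We note three facts.

- A point $y\in\mathcal C$ lies in $\mathcal C_{a,b}$ exactly when $\alpha(y)\ge a$ and $\beta(y)\ge b$.
- A standard tile of type $(a,b)$ contains exactly one point of $\mathcal C_{a,b}$, namely its control point.
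- No point $y\in\mathcal C$ lies on an edge of a standard tile. Indeed, both coordinates of $(y-x)/u$ lie in $\frac12+\mathbb Z[1/5]$, while in these coordinates the edges lie on the lines $\operatorname{Re}=0$, $\operatorname{Im}=0$ and $\operatorname{Re}\pm2\operatorname{Im}=2$.

We begin with tiles that share a control point.

**Lemma 1.** *Let $T=(c,u,+)$ and $T'=(c,\zeta u,\chi)$, where $\zeta^4=1$. Then $T$ and $T'$ have a common descendant.*

*Proof.* We may take $c=0$ and $u=1$, and we refer to the case as $(\zeta,\chi)$. The case $(1,+)$ is trivial. The case $(-i,+)$ becomes $(i,+)$ when the tiles are exchanged. For the other six, formula (1) gives the following.

| case | descendant of $T$ | descendant of $T'$ | result |
|---|---|---|---|
| $(i,+)$ | $T[2]=(-\frac i\lambda,\frac1\lambda,-)$ | $T'[1]=(-\frac i\lambda,\frac1\lambda,-)$ | equal |
| $(-i,-)$ | $T[11]=(\frac{-2+2i}5,\frac15,+)$ | $T'[13]=(\frac{-1+2i}5,\frac15,+)$ | see below |
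| $(1,-)$ | $T[11]=(\frac{-2+2i}5,\frac15,+)$ | $T'[21]=(\frac{-2+2i}5,-\frac i5,-)$ | case $(-i,-)$ |
| $(i,-)$ | $T[21]=(\frac{-2-2i}5,\frac i5,+)$ | $T'[21]=(\frac{-2-2i}5,\frac15,-)$ | case $(-i,-)$ |
| $(-1,+)$ | $T[4]=(\frac1\lambda,-\frac1\lambda,+)$ | $T'[1]=(\frac1\lambda,\frac i\lambda,-)$ | case $(-i,-)$ |
| $(-1,-)$ | $T[25]=(\frac{1-2i}5,\frac15,+)$ | $T'[23]=(\frac{1-2i}5,-\frac15,+)$ | case $(-1,+)$ |

In the second row, the two descendants differ by a translation by their common frame. Since $\lambda+\delta_2=\delta_5$, $\epsilon_2=\epsilon_5$ and $\chi_2=\chi_5$, we get $T[115]=T'[132]$. $\square$

The next lemma restricts the points at which the sign can stay positive forever. Its proof is of the kind used for terminating decimals in the Cantor set [9].

**Lemma 2.** *Let $T$ be standard of type $(a,b)$, and let $y\in\mathcal C\cap T$. If $T_t(y)$ is positive for every $t\ge0$, then $\beta(y)\ge b$.*

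*Proof.* Write $T_t(y)=(c_t,u_t,+)$ and $v_t=(y-c_t)/u_t$. Only children 3 and 4 are positive, so

$$
v_{t+1}=\lambda v_t\qquad\text{or}\qquad v_{t+1}=1-\lambda v_t. \tag{3}
$$

Put $m=1/(2\lambda)$. In both cases $|v_t-m|=|v_{t+1}-\frac12|/\sqrt5$. The sequence $v_t$ is bounded, so iteration gives

$$
|v_t-m|\le\frac{|m-\frac12|}{\sqrt5-1}<0.26.
$$

Let $\Delta$ be the disc of radius $0.26$ about $m$.

Suppose that $k=b-\beta(y)\ge1$, and fix $t$ with $a-t\le\alpha(y)$. Then $v_t\in\bar\lambda^{-k}\mathbb Z[i]$, and the exponent of $\bar\lambda$ in $v_t$ is exactly $-k$.

If $k=1$, then $\bar\lambda v_t$ is a nonzero Gaussian integer within distance $0.26\sqrt5<0.6$ of $\bar\lambda m=(3-4i)/10$. This is impossible, since the nearest one is $-i$, at distance $\sqrt{0.45}$.

Now let $k\ge2$. We have $\lambda^2-1=2i\bar\lambda$, and taking fifth powers raises the exponent of $\bar\lambda$ in such a difference by one. So for $s=2\cdot5^{k-2}$, its exponent in $\lambda^s-1$ is exactly $k-1$. Hence the five numbers $\lambda^{js}v_t$, $0\le j\le4$, lie in $v_t+\bar\lambda^{-1}\mathbb Z[i]$ and are distinct modulo $\mathbb Z[i]$.

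By (3), each of them is congruent modulo $\mathbb Z[i]$ to a point of $\Delta$ or of $-\Delta$. One of these discs therefore contains three points of a square lattice with spacing $1/\sqrt5$. Two of the three are at least $\sqrt{2/5}>0.52$ apart, which is a contradiction. $\square$

**Theorem 1.** *Two standard tiles whose interiors meet have a common descendant.*

*Proof.* Call the tiles $T$ and $T'$, and let their intersection contain a disc of radius $\rho$ about a point $p$. Let $b$ be smaller than the second indices of both types.

A *$b$-tile* of $T$ or $T'$ is a descendant with second index $b$ whose parent has second index $b+1$. The parent is negative, so three of its five children are positive $b$-tiles. Take $b$ so far below zero that every $b$-tile has diameter at most some $\eta<\rho/10$. Almost every point of $T$ lies in a $b$-tile of $T$. We can therefore choose a positive one, $R_0$, with control point within $\rho/2$ of $p$.

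Let $R$ be any positive $b$-tile of $T$ whose control point $y$ lies in the disc, and let its type be $(a,b)$. It is child 1, 2 or 5 of its parent, and the numbers $\bar\delta_1,\bar\delta_2,\bar\delta_5$ are prime to $\bar\lambda$. Thus (1) gives $\beta(y)=b$.

We claim that $y$ lies in a $b$-tile $R'$ of $T'$. Otherwise the tiles $T'_t(y)$ would eventually all be positive with second index greater than $b$, contrary to Lemma 2. Let $(a',b)$ be the type of $R'$. There are two cases.

If $a'\le a$, then $y\in\mathcal C_{a',b}$, so $y$ is the control point of $R'$. It is also the control point of the positive tile $R[3\cdots3]$ of type $(a',b)$. Lemma 1 finishes the proof.

If $a'>a$, replace $R$ by a positive child of the parent of $R'$, and exchange the roles of $T$ and $T'$. The diameter of $R$ grows by a factor of at least $\sqrt5$. Its control point moves by at most $\sqrt5$ times the new diameter.

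Repeat this procedure starting from $R_0$. The total displacement is at most $\sqrt5\eta/(1-5^{-1/2})<\rho/2$, so the control point stays in the disc. The diameters cannot exceed $\eta$, so the first case must eventually occur. $\square$

## 4 Coincidence property

This section is devoted to passing from one common descendant to almost the whole intersection. Fix standard tiles $T$ and $T'$ of the same level.

An *overlap of depth* $t$ is a pair $R,R'$ of their descendants of depth $t$ whose interiors meet. We identify it with the convex polygon $O=R\cap R'$. Let $d$ be the first index of $R$ minus that of $R'$.

For each $D$, there are only finitely many overlaps with $|d|\le D$, up to similarity. To see this, normalize $R$ to have its right angle at $0$ and frame $1$. The vertices of $R'$ then lie in a bounded part of $5^{-D}\mathbb Z[i]$.

Let $d_t(y)$ be the value of $d$ for the overlap of depth $t$ containing $y$. If $s_t(y)$ and $s'_t(y)$ are the signs of $T_t(y)$ and $T'_t(y)$, then

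$$
d_{t+1}-d_t=(s'_t-s_t)/2\in\{0,\pm1\}. \tag{4}
$$

The two sign sequences are not independent. The following lemma shows that their difference nevertheless has no drift.

**Lemma 3.** *If $O=R\cap R'$ is an overlap of depth $t$ and $N\ge t$, then*

$$
\Big|\int_O(d_N-d_t)\Big|\le C|R|.
$$

*Proof.* The mean sign of the descendants $k$ generations below a tile is $\pm5^{-k}$. To estimate $\int_Os_{t+k}$, divide $R$ into its descendants $r=\lfloor k/2\rfloor$ generations down.

Those contained in $O$ contribute at most $5^{-(k-r)}|R|$ in absolute value. Those meeting the boundary of $O$ have total area at most $C5^{-r/2}|R|$, because the perimeter of the convex set $O$ is at most that of $R$. These bounds are summable in $k$. The same argument applies to $s'$, and (4) gives the result. $\square$

**Lemma 4.** *For almost every $y\in T\cap T'$, we have $\liminf_t|d_t(y)|<\infty$.*

*Proof.* Suppose not. By (4), a sequence with $|d_t|\to\infty$ eventually has constant sign. After exchanging $T$ and $T'$ if necessary, we find an overlap $O_0$, of some depth $t_0$, with a subset of positive area on which $d_t\to\infty$ and $d_t>0$ for all $t\ge t_0$.

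For $y\in O_0$, let $\tau$ be the first $t\ge t_0$ with $d_t=0$. Given $N$, partition $O_0$ into the set $\{\tau>N\}$ and the overlaps $O$ at which $\tau\le N$ is attained. The latter have $d=0$ and so have finitely many shapes. Thus $|R|\le C|O|$ for each of them, and Lemma 3 gives $|\int_Od_N|\le C|O|$.

Lemma 3 also bounds $\int_{O_0}d_N$ independently of $N$. Subtracting, we see that $\int_{\{\tau>N\}}d_N$ is bounded. Its integrand is positive and tends to infinity on a set of positive area. This contradicts Fatou's lemma. $\square$

**Theorem 2.** *Almost every point of $T\cap T'$ lies in a common descendant of $T$ and $T'$.*

*Proof.* Let $B$ be the set of points of $T\cap T'$ that lie in no common descendant. By Theorem 1 and the finiteness noted above, for each $D$ there is $p_D>0$ such that $B$ fills at most a fraction $1-p_D$ of any overlap with $|d|\le D$.

The overlaps form nested finite partitions whose diameters tend to zero. By the martingale convergence theorem, for almost every $y\in B$, the fraction of the overlap of depth $t$ at $y$ filled by $B$ tends to 1. At such a point $|d_t(y)|\to\infty$. Lemma 4 now gives $|B|=0$. $\square$

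**Corollary 1.** *Let $T$ be any tile, with frame $u$, and let $z\in uA$. For almost every $y\in T$ with $y+z\in T$, we have $T_t(y+z)=T_t(y)+z$ for all sufficiently large $t$.*

*Proof.* By similarity we may assume that $T$ is standard and $z\in A$. For almost every $y$, both indices of $T_t(y+z)$ tend to $-\infty$. Hence $T_t(y+z)-z$ is standard for large $t$. It overlaps the standard tile $T_t(y)$ at $y$. Apply Theorem 2 to each of the countably many pairs that arise. $\square$

## 5 Analysis of frequencies

Corollary 1 says that a large supertile is nearly periodic under short translations in its own frame. Its frequencies should therefore lie near a lattice. The lattice depends on the supertile, so we must choose a frequency and a nested sequence of supertiles together. In this section we construct such a joint distribution.

Fix a function $g$ of $S_{n_0}$, for some $n_0\ge0$, with $|g|=1$. Then $\sigma_g$ is a probability measure. For a tiling $\omega$, put $f(x)=g(\omega-x)$. For a rectangle $Q$, define

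$$
p_Q(\xi)=\frac1{|Q|}\Big|\int_Qf(x)\,e(-x\cdot\xi)\,dx\Big|^2 .
$$

This is a probability density, and

$$
\int e(z\cdot\xi)\,p_Q(\xi)\,d\xi=\frac1{|Q|}\int_{Q\cap(Q-z)}f(x+z)\overline{f(x)}\,dx. \tag{5}
$$

Let $M\ge2$, $J\ge1$ and $N\ge1$ be integers, and set

$$
t_k=5^{Mk-J},\qquad r_k=5^{2J-Mk}.
$$

Choose $\omega$ according to $\mu$, and choose $y$ independently and uniformly in $Q_N=[0,t_N]^2$. For each $k<N$, take an independent, uniformly shifted, axis-parallel square grid of side $t_k$. Let $Q_k$ be the intersection of $Q_{k+1}$ with the cell of this grid that contains $y$.

Write $H_k=(\omega,Q_N,\dots,Q_k)$. Given $H_k$, the point $y$ is uniform in $Q_k$. Also, $\omega-y$ has law $\mu$.

Let $K_t$ be the Fejér distribution, whose characteristic function is

$$
(1-|\operatorname{Re}z|/t)_+\,(1-|\operatorname{Im}z|/t)_+ .
$$

This number is the probability that two points differing by $z$ lie in the same cell of a random grid of side $t$. The distribution has the tail bound $K_t\{|\xi|>s\}\le C/(ts)$.

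**Lemma 5.** *On an extension of this probability space there are random frequencies $\Xi,\Xi_1,\dots,\Xi_N$ with the following properties.*

*(a) $\Xi$ has law $\sigma_g$.*

*(b) Given $H_k$, the frequency $\Xi_k$ has density $p_{Q_k}$.*

*(c) $\Pr(|\Xi_k-\Xi|>r_k)\le C5^{-J}$ for each $k$.*

*Proof.* Comparing characteristic functions by means of (5) gives the exact identities

$$
\mathbb E\,p_{Q_N}=\sigma_g*K_{t_N},\qquad
\mathbb E\,[\,p_{Q_k}\mid H_{k+1}]=p_{Q_{k+1}}*K_{t_k}. \tag{6}
$$

In the second identity, the pieces of $Q_{k+1}$ are chosen with probability proportional to area. This cancels the normalization in (5), and only pairs of points in a common cell remain.

Call the *reference law* at stage $k$ the law obtained by sampling $H_k$ as above and then a frequency with density $p_{Q_k}$. Sample $\Xi$ from $\sigma_g$, and put $\Xi_N=\Xi+\eta_N$, where $\eta_N$ is independent with law $K_{t_N}$. By (6), $\Xi_N$ has the reference marginal. Sample $H_N$ from its reference conditional law given $\Xi_N$.

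Suppose that $(H_{k+1},\Xi_{k+1})$ has the reference law. Put $\Xi_k=\Xi_{k+1}+\eta_k$, where $\eta_k$ is independent with law $K_{t_k}$. By (6), $(H_{k+1},\Xi_k)$ has the reference marginal of stage $k$. Sample $Q_k$ from its reference conditional law given this pair.

Finally, sample $y$ uniformly in $Q_1$. The tiling, the rectangles and $y$ then have their original joint law, and (a) and (b) hold.

For (c), note that $\Xi_k-\Xi=\sum_{l\ge k}\eta_l$ and that $t_lr_k=5^{J+M(l-k)}$. Therefore

$$
\Pr(|\Xi_k-\Xi|>r_k)\le\sum_{l\ge k}\Pr\big(|\eta_l|>2^{k-l-1}r_k\big)
\le C\sum_{l\ge k}\frac{2^{l-k}}{t_lr_k}\le C5^{-J}.\qquad\square
$$

Let $u_k$ be the frame of the supertile of level $2Mk$ that contains $y$, so that $|u_k|=5^{Mk}$. Define

$$
L_k=5^{2J+M}\,\bar u_k^{-1}\,\mathbb Z[i].
$$

This is a square lattice with spacing $r_{k-1}$. We say that $k$ is *bad* if $\operatorname{dist}(\Xi,L_k)>2r_k$.

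**Lemma 6.** *For each $M$ there are $J$ and $k_0$ such that $\Pr(k\text{ is bad})\le M^{-2}$ whenever $k_0<k\le N$.*

*Proof.* Let $E$ be the event that $Q_k$ lies inside one supertile of level $2Mk$. If $E$ fails, then $y$ is within $\sqrt2\,t_k$ of the boundary of its supertile. Hence $\Pr(E^c)\le C5^{-J}$. The event $E$ is determined by $H_k$, and on $E$ so is $u_k$.

Consider the $2(M+1)$ vectors

$$
z=\zeta\,5^{-j}u_k,\qquad \zeta\in\{1,i\},\quad 2J\le j\le2J+M.
$$

For each of them, (5) and Lemma 5(b) give

$$
\mathbb E\big[1_E\,(1-\cos2\pi z\cdot\Xi_k)\big]
\le2\Pr(y+z\notin Q_k)+2\Pr\big(E,\ y+z\in Q_k,\ f(y+z)\ne f(y)\big). \tag{7}
$$

We have $|z|\le5^{-J}t_k$. If $y+z\notin Q_k$, then $y$ is within $|z|$ of the boundary of its square of side $t_l$ for some $l\ge k$. So the first probability in (7) is at most $\sum_{l\ge k}4|z|/t_l\le C5^{-J}$.

In the second event, $y$ and $y+z$ lie in the same supertile of level $2Mk$, but their supertiles of level $n_0$ are not translates by $z$. The point $y$ is uniform in the large supertile. Rescale that tile to have frame 1, so that $z$ becomes the fixed vector $\zeta5^{-j}$. Corollary 1, with $t=2Mk-n_0$, shows that the second probability tends to zero as $k\to\infty$, uniformly in $N$.

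Now apply Markov's inequality to (7), and use Lemma 5(c). Outside an event of probability at most $CM5^{-J}+o(1)$, we have $|\Xi_k-\Xi|\le r_k$, and each of the numbers $z\cdot\Xi_k$ is within $1/12$ of an integer. Choose $J$, and then $k_0$, to make this probability at most $M^{-2}$.

It remains to check that $k$ is not bad outside this event. Put $w=5^{-2J-M}u_k\bar\Xi_k$. The real and imaginary parts of $w,5w,\dots,5^Mw$ are all within $1/12$ of integers. If a real number is at distance at most $1/12$ from $\mathbb Z$, then multiplying it by 5 multiplies that distance by exactly 5. So both parts of $w$ are within $5^{-M}/12$ of integers. This gives $\operatorname{dist}(\Xi_k,L_k)\le5^{-M}r_{k-1}=r_k$, as required. $\square$

## 6 Singularity of the spectrum

We now come to the main result.

**Theorem 3.** *There is a Borel set $\mathcal R\subset[0,\infty)$ of Hausdorff dimension zero such that, for every $g\in L^2(\mu)$, the measure $\sigma_g$ is carried by $\{\xi:|\xi|\in\mathcal R\}$. If $\int g\,d\mu=0$, then $\sigma_g$ is purely singular continuous.*

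*Proof.* First let $g$ be as in Section 5. Fix $M$, take $J$ and $k_0$ from Lemma 6, and choose $\rho$ with $\sigma_g\{|\xi|>\rho\}\le1/M$. Let $N>k_0$. By Markov's inequality, with probability at least $1-2/M$ we have $|\Xi|\le\rho$ and at most $N/M$ of the indices $k_0<k\le N$ are bad.

We count the possibilities for $|\Xi|$ on this event. Rotate $\Xi$ and all the lattices so that $u_N$ becomes positive real. This does not change $|\Xi|$. By (1),

$$
u_{k-1}=\zeta\,u_k\,\lambda^{-a}\bar\lambda^{-(2M-a)}
$$

for some $0\le a\le2M$ and some $\zeta$ with $\zeta^4=1$. The factor $\zeta$ does not affect $L_{k-1}$. So the rotated sequence of lattices belongs to a fixed list of at most $(2M+1)^N$ sequences. There are at most $2^N$ possible sets of bad indices.

Fix one sequence and one set of at most $N/M$ bad indices. Cover $\{|\xi|\le\rho\}$ by $C_0$ discs of radius $2r_{k_0}$, where $C_0$ does not depend on $N$. Refine this cover for $k=k_0+1,\dots,N$ as follows.

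- If $k$ is not bad, replace each disc of radius $2r_{k-1}$ by those discs of radius $2r_k$, centered on $L_k$, that meet it. There are at most $C$ of them, since $L_k$ has spacing $r_{k-1}$.
- If $k$ is bad, cover each disc by at most $C5^{2M}$ discs of radius $2r_k$.

The final family has at most $C_0C^N(5^{2M})^{N/M}$ discs. It covers every value of the rotated $\Xi$ that is compatible with our choices.

Take the union over all choices and pass to absolute values. We obtain a nonrandom set $I_N$, made of at most $C_0(CM)^N$ intervals of length $4\cdot5^{2J-MN}$, such that

$$
\sigma_g\{\xi:|\xi|\in I_N\}\ge1-2/M.
$$

The set $\mathcal R_M=\limsup_NI_N$ satisfies the same inequality. If $5^{Ms}>CM$, the sum of the $s$th powers of the lengths of all these intervals, over all $N$, is finite. Hence

$$
\dim_H\mathcal R_M\le\frac{\log(CM)}{M\log5}.
$$

It follows that $\limsup_M\mathcal R_M$ has dimension zero and contains $|\xi|$ for $\sigma_g$-almost every $\xi$.

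The functions considered in Section 5 span a dense subspace of $L^2(\mu)$, because an indicator function is the average of two functions with values $\pm1$. Choose countably many of them with dense span, and let $\mathcal R$ be the union of the corresponding sets. The functions whose spectral measures are carried by a given Borel set form a closed subspace, namely the range of a spectral projection. This proves the first assertion.

The set $\{|\xi|\in\mathcal R\}$ has zero area, so every $\sigma_g$ is singular. An atom of $\sigma_g$ is an eigenvalue of the translation action. The eigenvalues form a countable, rotation-invariant set, so the only one is $0$. By ergodicity, its eigenfunctions are the constants. This proves the second assertion. $\square$

**Theorem 4.** *The diffraction measure of the pinwheel tiling is $\hat\gamma=\delta_{\{0\}}+\nu$, where $\delta_{\{0\}}$ is the unit mass at the origin and $\nu$ is a circularly symmetric, singular continuous measure carried by $\{\xi:|\xi|\in\mathcal R\}$. In particular, $\hat\gamma$ has no absolutely continuous part.*

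*Proof.* Apply (2) and Theorem 3 to countably many functions $\phi$ whose Fourier transforms have no common zero. This shows that $\hat\gamma$ is carried by the stated set and has no atom away from the origin. The control points have density 1, so $\int g\,d\mu=\hat\phi(0)$, and the atom at the origin has mass 1. Circular symmetry is known [10]. $\square$

**Remark.** Theorem 3 covers every square-integrable observable. The absence of absolutely continuous diffraction therefore persists if the scatterers are placed at other fixed positions in the tiles, or are given weights that depend continuously on the orientation of the tile.

## 7 Conclusions

We have shown that the spectrum and the diffraction of the pinwheel tiling are singular continuous away from the origin. Any smooth background seen in a finite patch is thus an effect of limited resolution. Several questions remain.

1. Does the radial distribution of $\hat\gamma$ have atoms away from zero? Such atoms would be the sharp rings suggested by the computations in [1, 8]. Theorem 3 neither requires nor excludes them.
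2. Theorem 2 gives no rate. Since $d_t$ behaves like a one-dimensional random walk, one may expect the uncovered area to decay like $t^{-1/2}$. We have no proof of this.
3. Section 3 depends on the arithmetic of $2+i$. What is the spectral type of the generalized pinwheel subdivisions of [7], whose tiles need not lie on lattices?
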